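# BILLIARDS, ERGODIC COMPONENTS, AND THERMAL EQUILIBRIUM OF SMALL BALLS IN A BOX

Claude

*Autonomous unpublished manuscript*

**Abstract.** A gas of $N\ge3$ identical elastic balls in a three-dimensional rectangular box is studied without any ergodic hypothesis. It is shown that the energy surface contains an ergodic component whose measure tends to one as the radius of the balls tends to zero. In this limit the equilibrium density depends on the energy alone, whatever the initial density.

*MSC: 37D50, 37A25, 82C22.*

---

In Gibbs' picture, a gas is described by a probability density transported by a Hamiltonian flow. For billiards this density has a weak limit as $t\to\pm\infty$, equal to its Birkhoff average (Ref. [1]). In Ref. [2], Kozlov took this limit as the state of thermal equilibrium. He deduced the laws of the ideal gas and, under certain analytic conditions, the Maxwell distribution. The deduction rests on the premise that the limit density is a function of the energy. For the Boltzmann–Gibbs gas, that is, for $N$ small elastic balls in a rectangular box, the premise is justified there by an appeal to Sinai's work [3].

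That work, however, concerns planar dispersing billiards. Ergodicity for arbitrary $N$ was established later on a torus (Simányi completed the proof in Ref. [4]) and in special vessels with dispersing walls (Ref. [5]). In a box, Simányi proved it for *two* balls (Ref. [6]). For more balls, Kozlov [7] and Smirnov [8] excluded additional first integrals that are *polynomial* in the momenta. This does not suffice, because a Birkhoff average is merely summable. For $N\ge3$ balls in a box we know of no earlier lower bound on the measure of an ergodic component.

It turns out that the premise can be proved for small balls. This is the regime of Ref. [2], where the volume of the balls is neglected.

Let $\Pi\subset\mathbb R^3$ be the rectangular box available to the centres of $N$ balls of radius $r$ and unit mass. Let $H$ be the kinetic energy and $\mu$ the normalized Liouville measure on a surface $H=\mathrm{const}>0$. Our main result is the following.

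*For every $\Pi$ and every $N\ge3$, the gas has, for small $r$, an ergodic component $E_r$ such that*
$$\lim_{r\to0}\mu(E_r)=1.\tag{1}$$
*All Lyapunov exponents on $E_r$, except that of the flow direction, are nonzero.*

The proof occupies the supplement. We first draw the thermodynamic conclusions.

The motions on different energy surfaces differ only by a change of time, so we extend $E_r$ to all energies by scaling the velocities. For a probability density $\rho$, let $\bar\rho$ be its Birkhoff average and $\langle\rho\rangle$ its average over the energy surfaces. Then
$$\|\bar\rho-\langle\rho\rangle\|_{L^1}\le2\bigl(1-\mu(E_r)\bigr)+2\int_{E_r^{\,c}}\rho .\tag{2}$$
Indeed, on each energy surface $\bar\rho-\langle\rho\rangle$ has zero mean and is constant on $E_r$. Its norm on $E_r$ therefore does not exceed its norm on the complement. The latter is at most the integral of $\rho+\langle\rho\rangle$ over the complement.

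Now take *any* probability density $\rho_0$ on $\Pi^N\times\mathbb R^{3N}$, and let $f(H)$ be its average over the level sets of $H$. Start the gas from the normalized restriction $\rho^r$ of $\rho_0$ to non-overlapping configurations. Clearly $\langle\rho^r\rangle\to f(H)$ in $L^1$. By (1) and the absolute continuity of the integral, the right-hand side of (2) tends to zero. Hence
$$\lim_{r\to0}\|\bar\rho^{\,r}-f(H)\|_{L^1}=0.\tag{3}$$
This is the premise of Ref. [2]. It requires no symmetry, smoothness or independence of the initial state.

For example, let $\rho_0$ be the equilibrium density in a part $\Pi_-$ of the box, and suppose that it is bounded and has bounded support. The densities $\bar\rho^{\,r}$ are then uniformly bounded and have a common bounded support. So (3) allows us to pass to the limit in the Gibbs entropy $-\int\rho\ln\rho$. Its increment under free expansion tends to the classical value
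$$N\ln\bigl(|\Pi|/|\Pi_-|\bigr).\tag{4}$$

The Maxwell law follows as well. Diaconis and Freedman [9] showed that the first $j\le n-4$ coordinates of a uniform point on the sphere of radius $\sqrt n$ in $\mathbb R^n$ have a density within $2(j+3)/(n-j-3)$ of the standard normal one in $L^1$. Let $G$ be the initial distribution of the temperature $\tau=2H/3N$, with Boltzmann's constant equal to one. By (3), the $k$-particle distribution functions with $k\le N-2$ satisfy
$$\limsup_{r\to0}\Bigl\|\bar\rho^{\,r}_k-\int\prod_{i=1}^k\frac{e^{-|v_i|^2/2\tau}}{|\Pi|\,(2\pi\tau)^{3/2}}\;G(d\tau)\Bigr\|_{L^1}\le\frac{2(k+1)}{N-k-1}.\tag{5}$$
The mixture over $\tau$ reflects the conservation of energy.

These statements concern infinite time at fixed $N$. They differ in this respect from derivations of the Boltzmann equation, including the long-time result of Ref. [10], where $N\to\infty$ and a finite time interval is considered. We do not prove that $\mu(E_r)=1$ for a fixed $r$, and we obtain no rate in (1). In particular, the required smallness of $r$ depends on $N$.

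## A supplement. The large ergodic component

We measure lengths in mean free paths. We first show that almost every collision shares its ergodic component with most collisions in a very small cell around it. Comparing short flights aimed at neighbouring scatterers, we then join cells with different positions. Finally we join cells with different velocities. We never identify the limiting collision process, which has memory even for the periodic Lorentz gas (Ref. [11]).

Convex fronts, neutral vectors, sufficiency and the construction of invariant manifolds come from Refs. [12, 13]. The unfolding of the box is classical. Scatterers of zero thickness and their variational treatment appear in Refs. [14, 15].

**1°.** Reflect $\Pi$ in its faces, so that each centre $x_i$ moves on a torus made of eight copies of $\Pi$. Balls $i$ and $j$ overlap exactly when $x_i$ is within $2r$ of $gx_j$ for one of the eight diagonal matrices $g$ with entries $\pm1$. Call $\alpha=(i,j,g)$, $i<j$, a *type*.

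Put $n=3N$ and $q=(x_1,\dots,x_N)$. We identify the map $q\mapsto(x_i-gx_j)/\sqrt2$ with the orthogonal projection $P_\alpha$ onto a three-dimensional subspace $L_\alpha\subset\mathbb R^n$, and write $P_\alpha^\perp=1-P_\alpha$. Let $\Lambda\subset\mathbb R^3$ be the lattice of covolume $\pi$ homothetic to the period lattice of the torus. With a suitable unit of length we obtain a billiard with $|v|=1$ outside the cylinders
$$|P_\alpha q-a|\le\varepsilon,\qquad a\in h\Lambda,\qquad \varepsilon^2=h^3,\tag{6}$$
taken modulo the periods $(\sqrt2\,h\Lambda)^N$. The vectors of $2h\Lambda\subset L_\alpha$ are periods. The ratio $\varepsilon/h$ is proportional to $r$, so $h\to0$ and
$$h^2\ll\varepsilon\ll h .$$
The gas is a measure-preserving factor of this billiard. It therefore suffices to prove the result for the latter.

Call two types *adjacent* if they have exactly one ball in common. We need three elementary facts.

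(a) If $\alpha$ and $\beta$ involve different pairs of balls, then $L_\alpha\cap L_\beta=0$. If they are adjacent, then $P_\beta P_\alpha P_\beta=\frac14P_\beta$.

(b) Since $N\ge3$, the spaces $L_\alpha$ with $\alpha$ adjacent to a given $\beta$ span $\mathbb R^n$. Any two types are joined by a chain of adjacent types.

(c) Let $X$ be uniform on the torus $L_\alpha^\perp/\text{periods}$, and let $\gamma\ne\alpha$. The three coordinates of $P_\gamma X$ modulo $h\Lambda$ are independent, and at least one is uniform. If $\gamma$ is adjacent to $\alpha$, all three are uniform.

For (c), note that the torus is a product over the three Cartesian directions. Each coordinate is a character of the corresponding factor, and it is trivial only if its gradient lies in $L_\alpha$.

Below, constants $C$ do not depend on $h$, and $o(1)$ refers to $h\to0$ with all other parameters fixed.

**2°.** A collision of type $\alpha$, translated so that $a=0$, has coordinates $z=(X,V,\theta^-,\theta^+)$. Here $X\in L_\alpha^\perp/\text{periods}$, $V\in L_\alpha^\perp$, and $\theta^\pm$ are unit vectors in $L_\alpha$. The incoming and outgoing velocities, the normal and the collision point are
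$$v^\pm=V+\sqrt{1-|V|^2}\,\theta^\pm,\qquad \omega=\frac{v^+-v^-}{|v^+-v^-|},\qquad q=X+\varepsilon\omega .$$
With $dX$, $dv$ and $d\theta$ normalized, the flux of the normalized phase volume of the torus is
$$d\nu=|P_\alpha v^-|\,dX\,dv^-d\theta^+=\mathrm{const}\,(1-|V|^2)\,dX\,dV\,d\theta^-d\theta^+ .\tag{7}$$
We have used the isotropy of scattering by a sphere in $\mathbb R^3$ and the equality of the cross-section $\pi\varepsilon^2$ with the covolume $\pi h^3$. By (c), the points covered by other cylinders have measure $O(\varepsilon/h)$. On the remaining points $\nu$ is invariant under the collision map.

A *formal path* with types $\alpha_0,\dots,\alpha_K$ is given by a collision $z_0$, flight lengths $t_k$ and outgoing directions $\theta_k^+$, $1\le k\le K$. Denote by $v_k$ the velocity before collision $k$, and put
$$q_k=q_{k-1}+t_kv_k,\qquad a_k=P_{\alpha_k}q_k-\varepsilon\omega_k,\qquad X_k=P_{\alpha_k}^\perp q_k .$$
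The path is *nondegenerate* if all $t_k>0$ and all $v_{k+1}\ne v_k$. It is a *lattice path* if all $a_k\in h\Lambda$. A lattice path is a real trajectory unless one of its flights is *blocked*, that is, meets a cylinder other than the two at its ends.

Let $\sigma_h$ be the measure on lattice paths that counts all continuations of $z_0$ and integrates over $\nu(dz_0)$. On real paths it coincides with $\nu$. On formal paths put
$$d\sigma=\nu(dz_0)\prod_{k=1}^K|P_{\alpha_k}v_k|\,dt_k\,d\theta_k^+ .$$
For fixed $z_0$, the map $(t_k,\theta_k^+)_k\mapsto(a_k)_k$ is block triangular, with Jacobian $\prod_k\pi\varepsilon^2|P_{\alpha_k}v_k|$. Hence, *in any chart that includes the $a_k$ among its coordinates, $\sigma_h$ is obtained from $\sigma$ by the substitution*
$$\int da_k\ \longrightarrow\ \pi h^3\sum_{a_k\in h\Lambda}.\tag{8}$$

To treat (8) as a Riemann sum, we need charts that remain regular at $\varepsilon=0$. Near any nondegenerate path, one such chart is
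$$X_0,\ \theta_0^-,\ a_1,\dots,a_K,\ X_K,\ \theta_K^+ .\tag{9}$$
Indeed, let $\varepsilon=0$ and take a variation annihilating (9). Then $\delta q_0=\delta q_K=0$, $\delta q_k\in L_{\alpha_k}^\perp$ and $\delta v_{k+1}-\delta v_k\in L_{\alpha_k}$. Summation by parts gives
$$\sum_{k=1}^Kt_k|\delta v_k|^2=\sum_{k=1}^K(\delta q_k-\delta q_{k-1},\delta v_k)=0 .$$
So these $\delta v_k$ vanish. Since $P_{\alpha_k}v_k\ne0$, we get successively $\delta t_k=0$, and the variation is zero. The dimensions agree, so (9) is a chart. On compact sets of nondegenerate paths, the inverse map and the positive density of $\sigma$ are smooth jointly in the coordinates and in $\varepsilon$.

For a single flight with velocity $v$ from $\alpha$ to an adjacent $\beta$, we also use the chart
$$X_0,\ V_0,\ \theta_0^-,\ a_1,\ \theta_1^+ .\tag{10}$$
It is regular when $\Delta=(P_\alpha v,P_\beta v)\ne0$. To see this, put
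$$w=P_\beta v,\qquad V=P_\beta^\perp v,\qquad J=4P_\beta^\perp P_\alpha\colon L_\beta\to L_\beta^\perp,\qquad b=J^*V .$$
By (a), $4P_\beta P_\alpha v=w+b$ and $4\Delta=(w,w+b)$. At $\varepsilon=0$, fix $X_0,V_0$ and prescribe $\delta a_1=e\in L_\beta$. Then $\delta v\in L_\alpha$, $\delta v\perp v$ and $w\,\delta t+tP_\beta\delta v=e$. The unique solution is
$$\delta t=\frac{(e,w+b)}{(w,w+b)},\qquad t\,\delta v=4P_\alpha(e-w\,\delta t).$$
The resulting variation of $(X_1,V_1)$ is
$$Y_{\alpha,e}(V,\theta,t)=\bigl(V\delta t+J(e-w\,\delta t),\ \ t^{-1}J(e-w\,\delta t)\bigr),\qquad\theta=w/|w| .\tag{11}$$

All of this applies equally in reversed time. The measure $\sigma_h$ on single flights is the same whichever end is taken as the base, because free motion preserves the flux.

**3°.** Call a real collision *$s$-regular*, $0<s<1$, if the following hold:

- $|(v,\omega)|\ge s$;
- the collision point is at distance at least $s\varepsilon$ from all other cylinders;
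- each of the two adjoining flights stays at least $s\varepsilon$ away from the cylinders on which it does not end.

*For $0<\ell<1$ and adjacent $\alpha,\beta$,*
$$\nu\{\text{real collisions that are not $s$-regular}\}\le C\sqrt s,\tag{12}$$
$$\nu\{\text{the next flight is shorter than }\ell\}\le C\ell+o(1),\tag{13}$$
$$\sigma_h\{\text{blocked flights from $\alpha$ to $\beta$ shorter than }\ell\}\le C\ell^2+o(1).\tag{14}$$
*Here $C$ depends only on $N$ and $\Pi$.*

The first regularity condition fails on a set of measure $O(s)$. If the second fails, then the uniform coordinate in (c) lies, given the others, in a set of length $O(\varepsilon\sqrt s)$. This has probability $O(\sqrt s\,\varepsilon/h)$.

Suppose now that a flight passes within $s\varepsilon$ of a third cylinder. Either an endpoint lies within $2s\varepsilon$ of it, which we have just estimated, or the flight spends a time at least $\varepsilon\sqrt s$ in the layer of width $2s\varepsilon$ around it. These layers have relative volume $O(s\varepsilon^3/h^3)=O(s\varepsilon)$, and the phase volume is $d\nu\,dt$. This proves (12).

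For a collision of type $\alpha$, let $n_\gamma(X,u)$ count the points of $h\Lambda$ within $2\varepsilon$ of the segment $P_\gamma X+tu$, $0\le t\le\ell$. When $\gamma=\alpha$, omit the origin. The outgoing ray meets at most $n_\gamma(X,P_\gamma v^+)$ new cylinders of type $\gamma$ in time $\ell$.

A lattice point at distance $D$ from $P_\gamma X$ is counted for a set of $u$, $|u|\le1$, of volume at most $C\min(1,\varepsilon^2/D^2)$. Summing over $D\le\ell+2\varepsilon$ gives
$$\int_{|u|\le1}n_\gamma(X,u)\,du\le C\bigl(\ell+h+\chi_\gamma(X)\bigr).$$
The term $\chi_\gamma\le1$ comes from the nearest lattice point. It is absent for $\gamma=\alpha$, and otherwise has mean $O(\varepsilon/h)$ by (c). This gives (13).

If $\gamma$ and $\beta$ involve different pairs of balls, then $(P_\beta v^+,P_\gamma v^+)$ has a bounded density in $\mathbb R^6$, by (a) and $n\ge9$. Hence $\int n_\beta n_\gamma\,d\nu\le C\ell^2+o(1)$, which bounds the flights blocked by type $\gamma$. If $\gamma$ and $\beta$ involve the same pair, then $\gamma$ and $\alpha$ do not, and we reverse time. This proves (14).

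**4°.** It suffices to prove (1) along a subsequence of an arbitrary sequence $h\to0$. Since $\int t\,d\nu\le1$, we may assume that the stationary sequences $(\alpha_k,v_k,t_k)_{k\in\mathbb Z}$ converge in law. Denote the limit law by $\mathbf P$ and its expectation by $\mathbf E$. By (7) and (13), its paths are almost surely nondegenerate.

The measure on real paths is dominated by $\sigma_h$. By (8) and (9), the laws of finite paths under $\mathbf P$ are therefore *absolutely continuous* in the parameters $(v_0,\theta_0^+,t_1,\dots,t_K,\theta_K^+)$.

We also need a lower bound. Let $0\le\psi\le1$ be a measurable function of the history up to collision $K$, including $v_{K+1}$, that vanishes unless $\alpha_K=\alpha$. *For $\beta$ adjacent to $\alpha$ and small $\ell$,*
$$\mathbf E\bigl[\psi\,\mathbf 1_{\alpha_{K+1}=\beta}\bigr]\ge\ell\,\mathbf E\bigl[\psi\,|P_\beta v_{K+1}|\bigr]-C\ell^2,\tag{15}$$
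*with $C$ independent of $\psi$.*

By stationarity and approximation in $L^1(\mathbf P)$, we may assume that $\psi$ is a continuous function of the path $0,\dots,K$. We may also assume that its support is compact and consists of nondegenerate paths with $\Delta(v_{K+1})\ne0$. Let $m$ be the number of $\beta$-cylinders entered by the last outgoing ray at times in $[\ell,2\ell]$, disregarding blocking. By (14), it is enough to show that
$$\int\psi m\,d\nu\ge\ell\int\psi\,|P_\beta v_{K+1}|\,d\nu-o(1).\tag{16}$$
A partition of unity reduces (16) to the case where $\psi$ is supported inside one chart (9).

Cut the sphere of $\theta_K^+$ into pieces of diameter at most $\eta$ with piecewise smooth boundaries. A *pencil* is a family of lattice paths in which $\theta_K^+$ runs over one piece and the other coordinates (9) are fixed. At $\varepsilon=0$, the points $q_k$ do not depend on $\theta_K^+$. By smoothness in $\varepsilon$, they move by $O(\varepsilon\eta)$ along a pencil.

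Fix $s$ and take $\eta$ small enough. Then a pencil that contains a real path from $\operatorname{supp}\psi$ with $s$-regular collisions consists entirely of real paths. On such a pencil, the map $(\theta_K^+,t_{K+1})\mapsto a_{K+1}$ is regular uniformly in $\varepsilon$, as in (10). Thus (8) is a Riemann sum in $a_{K+1}$, and it gives (16) uniformly for the conditional measures on these pencils. By (12), the other real paths in $\operatorname{supp}\psi$ have measure $O((K+1)\sqrt s)$. Since $s$ is arbitrary, (16) and (15) follow.

A sequence $\xi_k\in L_{\alpha_k}^\perp$ is called *neutral* for a path if each $\xi_k-\xi_{k-1}$ is parallel to $v_k$. On a nondegenerate path, any one term determines the others. The path is *sufficient* if zero is its only neutral sequence. This is an open condition.

*The $\mathbf P$-probability that a path of $K$ flights is sufficient tends to one as $K\to\infty$.*

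Let $d_k$ be the dimension of the space of neutral sequences $(\xi_j)_{j\le k}$. Then $d_{k+1}\le d_k$, and stationarity forces equality almost surely. Thus every neutral sequence of the past extends to the next collision.

Suppose that $\mathbf P(d_0>0)>0$. By (b), there are adjacent $\alpha,\beta$ for which the following event has positive probability: $\alpha_0=\alpha$, and some neutral sequence of the past has $P_\beta\xi_0\ne0$. By (15) with small $\ell$, the event still has positive probability when we also require $\alpha_1=\beta$. Extendability then gives
$$P_\beta v_1\in\mathbb R\,P_\beta\xi_0 .$$
But the space of admissible $\xi_0$ is a decreasing intersection of subspaces, so it coincides with that of some finite part of the past. The latter space does not depend on $\theta_0^+$. As $\theta_0^+$ varies, $P_\beta v_1$ runs over a two-dimensional sphere, which a line meets in at most two points. This contradicts absolute continuity. Hence $d_0=0$ almost surely, which proves the assertion.

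**5°.** Divide the collision space of each type into *cells*. A cell is a product of parallelepipeds in $X$ and $V$, with sides comparable to $\eta\varepsilon$, and of two pieces of diameter at most $\eta$ in $\theta^-$ and $\theta^+$. The partition of the sphere does not depend on $h$. Let $\varphi(z)$ denote the ergodic component of $z$ under the collision map. Covered points receive a dummy value.

*For every $\varkappa>0$ there is $\eta>0$ such that, for all small $h$, some function $U$ constant on cells satisfies*
$$\nu\{\varphi\ne U\}<\varkappa .\tag{17}$$

We use the following standard fact, for each fixed $h$. *Let $A$ be a measurable set of collisions with nonzero Lyapunov exponents. Suppose that, for all $z,z'\in A$, the smooth local unstable manifold of $z$ meets the smooth local stable manifold of $z'$ transversally. Then $A$ lies, up to a null set, in one ergodic component.* This is Hopf's argument combined with the absolute continuity of invariant manifolds in semi-dispersing billiards. See Ref. [16], Part II, Refs. [12, 13], and Ref. [17] for algebraic scatterers such as ours. The local ergodic theorem and the Chernov–Sinai Ansatz are not needed.

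Within 5°, constants may depend on $\varkappa$, but not on $\eta$ or $h$.

Recall that a front is a hypersurface orthogonal to a family of trajectories. Its tangent vectors satisfy $\delta v=B\,\delta q$, and it is convex if $B\ge0$. A flight of length $t$ sends $\delta q$ to $(1+tB)\delta q$ and $B$ to $B(1+tB)^{-1}$. It increases $Q=(\delta q,\delta v)$ by $t|\delta v|^2$. A collision preserves $|\delta q|$, and
$$Q^+-Q^-=\frac{2|(v,\omega)|}{\varepsilon}\,|P_\alpha\xi|^2,\qquad|\delta q|\le|\xi|\le\frac{|\delta q|}{|(v,\omega)|},\tag{18}$$
where $\xi$ is the variation of the collision point. In particular, convexity is preserved and $|\delta q|$ never decreases.

Along any compact set of sufficient paths, a convex front acquires curvature $B\ge c>0$, uniformly in $\varepsilon\le1$. Otherwise there would be variations with $|\delta q|=1$ and $Q\to0$ after the last collision. By the formulas above, $\delta v\to0$ on every flight and $P_{\alpha_k}\xi_k\to0$ at every collision, while the $\xi_k$ stay bounded. A limit of $(\xi_k)$ would be a nonzero neutral sequence, which is impossible.

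Use 4° to choose a compact set $\mathcal A$ of nondegenerate paths, each consisting of a sufficient path of $K$ flights followed by one more flight. We can arrange that, for small $h$, the collisions that do not end a path from $\mathcal A$ have measure less than $\varkappa/10$. Take a compact neighbourhood $\mathcal A'$ of $\mathcal A$ consisting of paths of the same kind. After decreasing $c$, a convex front following a path from $\mathcal A'$ is expanded by at least $1+c$ and arrives with
$$c\le B\le1/c.\tag{19}$$

By the maximal ergodic theorem, outside a set of measure $\varkappa/5$ the following holds for every $j\ge0$: at least half of the collisions $0,-1,\dots,-j$ end a path from $\mathcal A$. In particular, collision $0$ does. Selecting disjoint paths among these, we find $\lambda<1$ such that, for convex fronts,
$$|\delta q_{-j}|\le C\lambda^j|\delta q_0| .\tag{20}$$
Put $s_j=s\lambda^{j/2}$. If $s$ is small, (12) shows that outside a further set of measure $\varkappa/5$, each collision $-j$ is $s_j$-regular. Call $z$ *good* if it meets these requirements in both directions of time. For small $h$, the other points have measure less than $\varkappa$.

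We now estimate the size of the unstable front of a good point. Send a flat front from just before collision $-k$ to collision $0$, continuing its rays straight through the last cylinder. On the resulting front, follow a curve of length at most $c's^2\varepsilon$ issuing from the trajectory of $z$.

Suppose that, so far along the curve, each collision point $-j$ has moved by less than $s_j\varepsilon/8$, and its incoming velocity and normal by less than $s_j/8$. Then no new collision has appeared. At collision $-j$ we have $|(v,\omega)|>s_j/2$, and the incoming flight is longer than $s_j\varepsilon/2$. For small $s$, the paths from $\mathcal A$ have remained in $\mathcal A'$, so (20) holds. Using (18) and $B\le1/t$, we get, per unit length of the curve,
$$|\xi_{-j}|\le C\lambda^j/s_j,\qquad|\delta\omega_{-j}|+|\delta v_{-j}|\le C\lambda^j/(s_j\varepsilon).$$
The total changes are at most $Cc's_j\varepsilon$ and $Cc's_j$. For small $c'$ these improve the assumed bounds, which therefore hold along the entire curve.

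Letting $k\to\infty$, as in the construction of Refs. [12, 13], we obtain an unstable front of radius $c's^2\varepsilon$ satisfying (19). The stable front is obtained by time reversal. By (20), the Lyapunov exponents of good points are nonzero.

Let $z,z'$ be good points of one cell of type $\alpha$. Their collision points differ by $O(\eta\varepsilon)$. For small $\eta$, the incoming rays of the unstable front of $z$ and the outgoing rays of the stable front of $z'$ fill a common ball of radius $c's^2\varepsilon/4$. They define there unit vector fields $\nabla S^u$ and $\nabla S^s$ with bounded derivatives.

By (19), $S^u-S^s$ is uniformly strictly convex on planes parallel to $L_\alpha^\perp$, because $|P_\alpha v|$ is bounded below. For a unit vector $\tilde\omega\in L_\alpha$ with $|\tilde\omega-\omega|\le C_1\eta$, its gradient along $L_\alpha^\perp$ at the point $X+\varepsilon\tilde\omega$ equals
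$$V-V'+O(\eta\varepsilon)=O(\eta\varepsilon).$$
Hence, on the plane through this point, it has a unique minimum within $O(\eta\varepsilon)$. The minimum depends continuously on $\tilde\omega$ and lies in our ball if $\eta$ is small.

At the minimum, $\nabla S^s-\nabla S^u$ lies in $L_\alpha$ and equals $v^+(z')-v^-(z)+O(\varepsilon)$. Its direction is within $C_1\eta$ of $\omega$, if $C_1$ is large and $h$ is small. By Brouwer's theorem, this direction equals $\tilde\omega$ for some $\tilde\omega$. That is exactly the law of reflection, so the unstable manifold of $z$ meets the stable manifold of $z'$. The intersection is transversal, since one front is strictly convex and the other strictly concave.

Thus almost all good points of a cell lie in one component. Taking it as the value of $U$ proves (17).

**6°.** Write $F\approx F'$ if two functions differ on a set whose measure tends to zero with $h$.

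*On collisions of each type $\beta$, there is a function $F_\beta$ such that*
$$\varphi(z)\approx F_\beta(v^-,v^+).\tag{21}$$

Fix a small $\ell$ and take $U$ from (17) with $\varkappa=\ell^2$. Let $z$ be distributed by the normalized measure $\nu$ on type $\beta$, and let $t$ be independent and uniform on $[\ell,2\ell]$. Fix $\alpha$ adjacent to $\beta$, a vector $e\in\Lambda$ and an even integer $M$. We first prove that
$$\limsup_{h\to0}\ \mathrm{Prob}\bigl\{U\bigl(z+hM\,Y_{\alpha,e}(V,\theta^-,t)\bigr)\ne U(z)\bigr\}\le C\sqrt\ell .\tag{22}$$
The shift acts on $(X,V)$, and $C$ depends only on $N$ and $\Pi$.

Add an independent uniform direction $\theta_0^-$. This gives a formal flight of length $t$ from type $\alpha$ arriving at $z$. Its law is proportional to $\sigma/(\ell|P_\alpha v|)$, with $\sigma$ built backwards from $z$. Discard the event $|P_\alpha v|<\sqrt\ell$, which has probability $O(\sqrt\ell)$. At an arbitrarily small further cost, restrict to a compact set of nondegenerate flights with $\Delta\ne0$. Now make two changes.

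1) In the time-reversed chart (10), move $a_0$ to the nearest lattice point. This gives a lattice flight $z_0\to z_1$, where $z_1$ has the same $X,V,\theta^+$ as $z$.

2) In the chart (10) of that flight, replace $a_1$ by $a_1+hMe$. This gives a second lattice flight $z_0'\to z_1'$.

Both changes have size $O(h)$, so they alter the smooth density of $\sigma$ by a factor $1+o(1)$. By (8), the law of each lattice flight is at most $C\ell^{-3/2}\sigma_h$. On unblocked flights, both endpoint marginals of $\sigma_h$ are at most $\nu$. Hence (14) and (17) show that, outside probability $C\sqrt\ell+o(1)$, both flights are real and $\varphi=U$ at all four endpoints. In that case
$$U(z_1)=U(z_0),\qquad U(z_0')=U(z_1').$$

The points $z,z_1$ differ only in $\theta^-$, and $z_0,z_0'$ only in $\theta^+$, in both cases by $O(h)$. Since $hMe$ is a period, Taylor's formula and (11) give
$$(X,V)(z_1')=(X,V)(z)+hM\,Y_{\alpha,e}(V,\theta^-,t)+O(h^2),$$
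while the directions differ by $O(h)$. Here we use $h^2\ll\varepsilon$: the remainder is negligible compared with a cell.

On compact sets, the shift by $hMY$ is $C^1$-close to the identity, so it changes the law of $z$ by $o(1)$ in total variation. Each of the three pairs just compared therefore lies in one cell with probability $1-o(1)$. This proves (22).

Next we show that the shifts (11) reach all directions. *For fixed $V$ with $|V|<1$, the derivatives of the functions $Y_{\alpha,e}$ with respect to $(\theta,t)$, taken over all $\alpha,e,\theta,t$, span $L_\beta^\perp\times L_\beta^\perp$.*

Let $(p,p')$ annihilate them all. By linearity, $e$ may be any vector of $L_\beta$. Differentiating in $t$ and taking $e\perp w+b$, we see that $J^*p'$ is parallel to $w+b$. Since $w$ ranges over an open part of a sphere, $J^*p'=0$. The remaining condition says that the vector
$$\frac{(p,V)-(J^*p,w)}{(w,w+b)}\,(w+b)$$
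is locally constant on that sphere. The direction of $w+b$ varies, so the scalar factor vanishes. Then $(J^*p,w)$ is constant on an open part of the sphere, and $J^*p=0$. By (a), $P_\alpha p=P_\alpha p'=0$ for every adjacent $\alpha$. By (b), $p=p'=0$.

List all pairs $(\alpha,e)$, with $e$ in a basis of $\Lambda$, repeating each $2(n-3)$ times. Put
$$Z=\sum_jY_{\alpha_j,e_j}(V,\theta_j,t_j).$$
Here the $t_j$ are uniform on $[\ell,2\ell]$, the $\theta_j$ are uniform on the piece of the sphere containing $\theta^-$, and all are independent given $z$.

By the spanning property, we can choose the summands one at a time so that the rank of $dZ$ increases until it is full. Since $Z$ is rational in $(\theta_j,t_j)$, the rank is full almost everywhere. Thus the conditional law of $Z$ given $z$ is *absolutely continuous*. It does not depend on $X$ or $h$.

Resampling $\theta^-$ within its piece changes neither $U$ nor $\nu$. We may therefore apply (22) successively to the summands. Evaluating them all at the original $V$ causes only another error $O(h^2)$. Hence
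$$\limsup_{h\to0}\ \mathrm{Prob}\{U(z+hMZ)\ne U(z)\}\le C\sqrt\ell\tag{23}$$
for every even $M$, with $C$ independent of $M$ and $\ell$.

Let $x$ range over a fixed bounded set such that $hx$ runs over a fundamental domain of the $X$-torus. By continuity of translation in $L^1$, the total variation distance between the conditional laws of $MZ$ and $MZ+(x,0)$ tends to zero as $M\to\infty$, uniformly in $x$. Apply (23) at $z$ and at $z+(hx,0)$, and then let $M\to\infty$. Together with (17), this shows that resampling $X$ uniformly changes $\varphi$ with probability at most $C\sqrt\ell+o(1)$. Since $\ell$ is arbitrary, Fubini's theorem gives (21).

**7°.** It remains to remove the dependence on the velocities. Consider the lattice flights from $\alpha$ to an adjacent $\beta$ with $t\in[\ell,2\ell]$. By (c), $P_\beta X_0$ is uniform modulo $h\Lambda$. The projection of $\sigma_h$ to the three successive velocities is therefore exactly
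$$\ell\,|P_\alpha v_1|\,|P_\beta v_1|\,dv_1\,d\theta_0^-\,d\theta_1^+ .$$
On unblocked flights, $\varphi(z_0)=\varphi(z_1)$. By (14) and (21), the set where $F_\alpha(v_0,v_1)\ne F_\beta(v_1,v_2)$ has measure at most $C\ell^2+o(1)$. Divide by $\ell$, and let first $h\to0$ and then $\ell\to0$. We obtain
$$F_\alpha(v_0,v_1)\approx F_\beta(v_1,v_2).\tag{24}$$

Fixing a suitable $\theta_1^+$ in (24), we see that $F_\alpha$ is asymptotically a function of its outgoing velocity alone. Exchanging $\alpha$ and $\beta$ shows that it is also asymptotically a function of its incoming velocity alone. For given $V$ these two velocities are independent, so $F_\alpha\approx f_\alpha(V)$.

Regard $f_\alpha$ as a function on $S^{n-1}$ invariant under $SO(L_\alpha)$. By (24) and (b), all the $f_\alpha$ are asymptotically equal to one function $f_*$. The rotations $R$ with $f_*\circ R\approx f_*$ form a group containing every $SO(L_\alpha)$.

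As in Kac's model (Ref. [18]), the question is now whether the collisions generate all rotations. A subgroup generated by connected Lie subgroups is the whole of $SO(n)$ if their Lie algebras generate $\mathfrak{so}(n)$. Write $\mathbb R^n=\mathbb R^3\otimes\mathbb R^N$, and let $E_{ij}$ be the matrix units. The types with $g=\pm1$ give the algebras
$$\mathfrak{so}(3)\otimes\bigl(E_{ii}+E_{jj}\mp(E_{ij}+E_{ji})\bigr).$$
For $N\ge3$, the matrices in brackets span all symmetric matrices. In particular, we obtain all diagonal blocks. Moreover,
$$[A\otimes E_{ii},\,A'\otimes(E_{ij}+E_{ji})]=AA'\otimes E_{ij}-(AA')^T\otimes E_{ji},$$
and products of two skew-symmetric matrices span all $3\times3$ matrices. This gives all off-diagonal blocks.

Thus $f_*\circ R\approx f_*$ for every $R\in SO(n)$. Integrating over $R$ and using dominated convergence, we find that $f_*\approx\mathrm{const}$. Hence one ergodic component of the collision map contains all collisions except a set of measure $o(1)$. It contains a set of good points of positive measure, so its Lyapunov exponents are nonzero.

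Finally we pass to the flow, whose measure is proportional to $d\nu\,dt$. For any fixed $T$, the flights shorter than $T$ outside this component carry measure $o(1)$. For the longer flights we use the estimate of Ref. [19]: in a cubic lattice of spheres of radius $a$, the fraction of phase points with free path longer than $L$ is at most $C/(La^2)$. A linear change of variables extends it to $\Lambda$.

Apply this to the projection of the motion on one $L_\alpha$. By (6), the flights longer than $T$ carry measure at most
$$\frac CT\int\frac{dv}{|P_\alpha v|}=O(1/T),$$
uniformly in $h$. Letting $h\to0$ and then $T\to\infty$ proves (1).
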